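\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb R)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Hyperbolic 4-space is a Bundle of Hyperbolic Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Lipschitz fibration of real hyperbolic $4$--space over the hyperbolic plane which has bounded geometry and whose fibers are uniformly quasi-isometric to the hyperbolic plane. The universal cover of a hyperbolic surface bundle over a surface would carry such a fibration, and these manifolds are conjectured not to exist. Our result shows that the large-scale form of this conjecture is false. The fibration is assembled from open book decompositions of the $3$--sphere whose bindings follow the stages of Peano's space-filling curve. The main step is a refinement procedure under which the geometry of these open books stays bounded.
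\end{abstract}

\maketitle

\section{Introduction}

Surface bundles have a central place among hyperbolic $3$--manifolds. Thurston proved that the mapping torus of a pseudo-Anosov homeomorphism is hyperbolic \cite{Thurston}, and Agol proved that every closed hyperbolic $3$--manifold has a finite cover of this form \cite{Agol}. Lifting such a bundle gives a fibration $\HH^3\to\R$ whose fibers are uniformly quasi-isometric to $\HH^2$. The circle at infinity of each fiber fills the sphere at infinity of $\HH^3$ \cite{CT}.

A long-standing problem asks for the analogue in dimension four: can a closed surface bundle over a surface carry a metric of constant curvature $-1$? The question is attributed to Mess, and appears in \cite[Question 15]{Kapovich} and \cite[Question 4.1]{Reid}; see \cite{KL} for its history. The conjectured answer is no, since an example would contradict the expected vanishing of the Seiberg--Witten invariants of hyperbolic $4$--manifolds \cite{LeBrun,Reid}. Kent and Leininger have recently constructed atoroidal surface bundles over surfaces \cite{KL}, but the problem remains open \cite[Section 5]{Stover}.

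The universal cover of an example would be a \emph{metric bundle} in the sense of Mj and Sardar \cite{MS}; see also Whyte's coarse bundles \cite{Whyte}. Forgetting the deck group leaves the following large-scale form of the problem. A negative answer to it would prove the conjecture.

\begin{question}\label{q:main}
Is $\HH^4$ a metric bundle over $\HH^2$ with fibers uniformly quasi-isometric to $\HH^2$?
\end{question}

The two evident fibrations of $\HH^4$ over $\HH^2$ do not qualify. The coordinate projection between upper half-spaces has Euclidean fibers. Fermi coordinates about a totally geodesic plane give fibers of curvature $-1/\cosh^2 r$, and these are not uniformly hyperbolic. The closest earlier result that we know is due to Mj and Sardar \cite{MS}. Using the hyperbolic planes in Teichm\"uller space found by Leininger and Schleimer \cite{LS}, they built bundles with the required base and fibers whose total spaces are Gromov hyperbolic. Their method does not determine the quasi-isometry type of the total space.

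We answer Question \ref{q:main} positively. In the statement, a \emph{uniform Lipschitz submersion} is a map which is uniformly bi-Lipschitz equivalent to a projection on all balls of a fixed radius; see Definition \ref{def:submersion}.

\begin{theorem}\label{thm:main}
There is a uniform Lipschitz submersion $F\colon\HH^4\to\HH^2$ whose fibers, with their path metrics, are planes uniformly quasi-isometric to $\HH^2$. In particular, after rescaling the base, $F$ is a metric bundle. Every fiber accumulates on all of $\partial\HH^4$.
\end{theorem}

Mj and Sardar showed that the inclusion of a fiber into a hyperbolic metric bundle extends continuously to the Gromov boundaries, provided the fibers are uniformly hyperbolic and the centers of ideal triangles are uniformly coarsely dense in them \cite[Section 5]{MS}. We therefore obtain a four-dimensional counterpart of the Cannon--Thurston curves.

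\begin{corollary}
The inclusion of each fiber of $F$ extends to a continuous surjection $S^1\to\partial\HH^4$.
\end{corollary}

\subsection{The role of the group and further questions}

We make no claim that $F$ is equivariant under a lattice, and Theorem \ref{thm:main} does not decide whether hyperbolic surface bundles over surfaces exist. It shows that the large-scale geometry of the lifted fibration cannot by itself rule them out. Any proof of the conjecture must use the deck group or the compactness of the quotient in a further way.

The complex hyperbolic case is an interesting test, because there the equivariant question is known to have a negative answer \cite{Kapovich}.

\begin{question}
Is the complex hyperbolic plane a metric bundle over $\HH^2$ with fibers uniformly quasi-isometric to $\HH^2$?
\end{question}

Our construction uses the cyclic order on the boundary of the base, so it does not immediately extend to higher dimensions.

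\begin{question}
For $n\ge5$, is $\HH^n$ a metric bundle over $\HH^{n-2}$ with fibers uniformly quasi-isometric to $\HH^2$?
\end{question}

\subsection{Outline of the paper and summary of the proof}

The fibration given by Fermi coordinates appears at infinity as the open book decomposition of $S^3$ with disc pages, the pages being indexed by $\partial\HH^2$. Its fibers are definitely curved only near the plane spanned by the binding. To make them curved everywhere, we let the binding move as we go out to infinity, so that it is dense at every scale.

Section \ref{sec:background} collects some background. In Section \ref{sec:grids} we encode open books by labelling the vertices of a cubical grid with points of $\partial\HH^2$. We give inequalities under which a labelling can be refined without changing the topological type of the open book. The binding visits the cubes in the order of Peano's curve \cite{Peano}, although we will not need this fact.

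Section \ref{sec:refinement} is the heart of the paper. It shows that these inequalities can be solved through infinitely many refinements, with only finitely many local configurations up to M\"obius transformations (Proposition \ref{prop:refine}). We represent labels by vectors in $\R^2$ and work with their determinants, which are signed versions of Penner's $\lambda$--lengths \cite{Penner}. Each refinement loses a definite amount in the estimates. We recover the loss beforehand by moving the point from which each label is viewed a long way towards that label.

In Section \ref{sec:fibration} we interpolate between successive open books to obtain a submersion from $\HH^4$ to the light cone, and then push it onto the hyperboloid. Finally, we prove a linear isoperimetric inequality for the fibers by counting the linking of a loop with a coarsely dense family of planes.

\section{Background}\label{sec:background}

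\subsection{Conventions}

Homeomorphisms and embeddings of compact spaces are always bi-Lipschitz. Two maps $u,u'$ with the same target are \emph{equivalent} if $u=u'\circ h$ for a homeomorphism $h$, which we call an \emph{equivalence}. We write $a\lesssim b$ if $a\le Kb$ for an absolute constant $K$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\subsection{Vectors and the hyperbolic plane}

Let $[\psi,\chi]$ denote the determinant on $\R^2$. We regard a point $c\in\HH^2$ as a Euclidean norm $|\cdot|_c$ on $\R^2$ whose orthonormal bases have determinant $\pm1$. Then
\[
E(c,c'):=e^{d(c,c')/2}=\max_{\psi\ne0}|\psi|_c/|\psi|_{c'} .
\]
The circle $\partial\HH^2$ is the set of lines in $\R^2$. The angle $\angle_c$ between lines gives it total length $\pi$. A \emph{frame} is a pair $(c,\xi)\in\HH^2\times\partial\HH^2$, or equivalently a unit tangent vector.

We often lift points of $\partial\HH^2$ to the universal cover, and write $\xi\mapsto\xi+\pi$ for the deck translation. A lifted point determines a ray in $\R^2$. If $\xi-\pi<\xi'<\xi+\pi$, and $\psi,\psi'$ span the corresponding rays, then $\xi<\xi'$ if and only if $[\psi,\psi']>0$. The positive combinations of $\psi$ and $\psi'$ sweep out the interval between $\xi$ and $\xi'$.

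\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item $|[\psi,\chi]|\le|\psi|_c\,|\chi|_{c'}\,E(c,c')$.
\item $E(a,b)E(c,c')\lesssim E(a,c)E(b,c')+E(a,c')E(b,c)$. In particular, if $c$ lies on the geodesic from $a$ to $b$, then
\[
E(c,c')\lesssim \frac{E(a,c')}{E(a,c)}+\frac{E(b,c')}{E(b,c)} .
\]
\item Let $(c_1,\xi_1)$ and $(c_2,\xi_2)$ be frames with $d(c_1,c_2)\le2$, and put $s=\sin\angle_{c_1}(\xi_1,\xi_2)$. For $0<\lambda_i\le1$, move $c_i$ a distance $\log(1/\lambda_i)$ towards $\xi_i$ to obtain $c_i'$, and let $\psi_i\in\xi_i$ be a unit vector for $c_i'$. Then
\[
|[\psi_1,\psi_2]|\asymp\frac{s}{\sqrt{\lambda_1\lambda_2}},\qquad
E(c_1',c_2')\asymp\frac{s+\lambda_1+\lambda_2}{\sqrt{\lambda_1\lambda_2}} .
\]
Moreover $\tan\angle_{c_1'}(\xi_1,\xi)=\lambda_1^{-1}\tan\angle_{c_1}(\xi_1,\xi)$ for every $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from $|[\psi,\chi]|\le|\psi|_c|\chi|_c$, and (2) is the four-point condition for $\HH^2$. For (3), let $(e_i,f_i)$ be an orthonormal basis for $c_i$ with $e_i\in\xi_i$. Then $(\lambda_i^{-1/2}e_i,\lambda_i^{1/2}f_i)$ is an orthonormal basis for $c_i'$, which gives the first and last formulas. The number $E(c_1',c_2')$ is comparable to the largest determinant between a vector of one new basis and a vector of the other. The four determinants between the old bases are $\lesssim1$. When $s$ is small, $|[e_1,f_2]|\asymp|[f_1,e_2]|\asymp1$, since the change of basis has determinant $\pm1$. This gives the remaining formula.
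\end{proof}

\subsection{Lipschitz submersions}

\begin{definition}\label{def:submersion}
A map $F$ from a Lipschitz $4$--manifold to a Lipschitz surface is a \emph{Lipschitz submersion} if every point has a neighborhood with a map $z$ to $\R^2$ such that $(z,F)$ is a bi-Lipschitz embedding. It is \emph{uniform} if the neighborhoods can be taken to be balls of a fixed radius, with a fixed bi-Lipschitz constant.
\end{definition}

The charts $(z,F)$ are open by invariance of domain. A chart remains a chart if $F$ is perturbed by a map of small enough Lipschitz constant.

A \emph{metric bundle} \cite{MS} is a $1$--Lipschitz surjection of geodesic spaces with two properties. First, the fibers are geodesic spaces in their path metrics, and distance in a fiber is bounded by a fixed function of distance in the total space. Second, if $\gamma$ is a geodesic of length at most $1$ in the base, then every point over $\gamma$ is joined to both end fibers by paths over $\gamma$ of uniformly bounded length. The next lemma is a Lipschitz version of Ehresmann's argument.

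\begin{lemma}\label{lem:bundle}
A uniform Lipschitz submersion $F\colon\HH^4\to\HH^2$ is a metric bundle after rescaling the base, and its fibers are homeomorphic to $\R^2$.
\end{lemma}

\begin{proof}
Let $r$ be the radius in Definition \ref{def:submersion}. Choose a maximal $r/8$--separated set $\{x_i\}$, and color it with finitely many colors so that the balls $B(x_i,r)$ of each color are disjoint. Choose uniformly Lipschitz functions $\chi_i$ with values in $[0,1]$, equal to $1$ on $B(x_i,r/4)$ and to $0$ outside $B(x_i,r/2)$.

Suppose $d(F(x),b)\le\epsilon$, where $\epsilon$ is small. In the chart at $x_i$, move $x$ so that $z$ is unchanged and $F(x)$ travels the fraction $\chi_i(x)$ of the way to $b$. Do this for each color in turn, and call the result $H(x,b)$. For small $\epsilon$ the total displacement is less than $r/8$, so one of the fractions is $1$. Thus $F(H(x,b))=b$. Also $H(x,F(x))=x$, and $H$ is locally Lipschitz with a uniform constant.

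It follows that geodesics lift to paths of proportional length. Iterating $H$ in steps of size $\epsilon$ along the geodesic from $F(x)$ to $b$ gives a retraction $\HH^4\to F^{-1}(b)$. Its local Lipschitz constant at $x$ is bounded in terms of $d(F(x),b)$. Applying it to a geodesic between two points of the fiber gives the required bound on fiber distance. Finally, the fiber is a surface and a retract of $\HH^4$, so it is a plane.
\end{proof}

\section{Labelled grids and open books}\label{sec:grids}

In this section we define labellings of cubical grids and the operation of cutting them. We then attach an open book to a labelling, and show in Proposition \ref{prop:openbook} that cutting changes it only by a homeomorphism preserving every cell.

\subsection{Labellings}

A \emph{grid} is a box $[0,n_1]\times[0,n_2]\times[0,n_3]$, with each $n_i$ odd, divided into unit cubes. A vertex is a \emph{pole} if its three coordinates have the same parity. Each cube has two poles, at opposite corners. Its other six vertices form a hexagon, which we orient by the following cyclic order on parity classes:
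\begin{equation}\label{eq:hexagon}
100,\quad110,\quad010,\quad011,\quad001,\quad101 .
\end{equation}
An edge is \emph{polar} if it contains a pole, and \emph{equatorial} otherwise. The equatorial edges are oriented by \eqref{eq:hexagon}.

Each square contains exactly one pole. We name its vertices $v,w,w',v'$ in cyclic order, where $v$ is the pole, and we call $wv'$ the \emph{main diagonal}. There are two such namings. The naming is \emph{positive} if $w,w',v'$ follow the order \eqref{eq:hexagon}. We state everything for positively named squares. For the other naming, all inequalities between labels and all signs of determinants are reversed.

Suppose each vertex $x$ has a label $\theta(x)\in\partial\HH^2$, adjacent vertices have distinct labels, and each edge $e$ is assigned one of the two arcs $I(e)$ between the labels of its ends. Then labels can be lifted along edge paths. We write $x<y$ for an inequality between lifted labels.

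\begin{definition}\label{def:labelling}
A \emph{labelling} consists of labels and arcs as above, together with a coordinate direction at each pole, called its \emph{axis}, such that the following hold.
\begin{enumerate}
\item[(L1)] A square perpendicular to the axis of its pole is called \emph{cyclic}. Going once around it we have $v<w<w'<v'<v+\pi$.
\item[(L2)] Any other square $f$ is called \emph{flat}. Its labels lift to a closed loop, whose image projects injectively to an arc $I(f)$. We have $w<v'$. Moreover $f$ is not a \emph{saddle}: neither pair of opposite vertices lies entirely above the other pair.
\item[(L3)] An oriented equatorial edge along which the label decreases is called \emph{reversed}. The reversed edges are pairwise disjoint.
\end{enumerate}
A polar edge is \emph{axial} if it is parallel to the axis of its pole.
\end{definition}

A flat square fails to be a saddle exactly when the label has one local maximum and one local minimum on its boundary. We record two consequences of the definition. First, the hexagon of a cube bounds the three squares at a pole, and exactly one of these is cyclic. So the label increases by $\pi$ around the hexagon. Second, if we lift along the path $v,w,w',v'$ in any square, then
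\begin{equation}\label{eq:vv}
v<v'\quad\text{unless $vv'$ is axial.}
\end{equation}
For a cyclic square this is part of (L1). If the square is flat and $vv'$ is not axial, then $vv'$ lies in an adjacent cyclic square. There $v'$ is the first of the three hexagon vertices, so the label increases from $v$ to $v'$.

\subsection{Cuts}

Let $N\ge3$ be odd. A \emph{cut} in a coordinate direction divides every cube into $N$ slabs perpendicular to that direction. After stretching by $N$ we have a grid again, and the old vertices keep their parity classes. Label the new vertices on each subdivided edge $e$ by distinct interior points of $I(e)$, in order.

Consider a square parallel to the direction of the cut. Name it so that $vw$ and $v'w'$ are the subdivided edges, and denote their vertices by
\[
v=X_0,X_1,\dots,X_N=w,\qquad v'=Y_0,Y_1,\dots,Y_N=w' .
\]
Lift the labels along $v,w,w',v'$. They then lie in an interval of length less than $\pi$.

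\begin{definition}\label{def:admissible}
The cut is \emph{admissible} if, in every such square,
\begin{equation}\label{eq:admissible}
X_i<Y_j\qquad\text{whenever } i\ge1,\quad j\le N-1,\quad|i-j|\le1 .
\end{equation}
In this case we assign to the new edge $X_jY_j$ the interval between these lifts, and we take the axis of each new pole to be the direction of the cut.
\end{definition}

\begin{lemma}\label{lem:cut}
An admissible cut produces a labelling. All the new squares perpendicular to the cut are cyclic, and none of their edges is axial or reversed.
\end{lemma}

\begin{proof}
A new perpendicular square meets the four subdivided edges of a cube in vertices $X,Y,X',Y'$, listed in the order in which these edges meet the hexagon. The label increases by $\pi$ around the hexagon, so \eqref{eq:admissible} gives $X<Y<X'<Y'<X+\pi$. For odd $j$ the vertices $X_j,Y_j$ have the parity classes of $w,w'$, so this is the direction required by (L1). In particular the new edges are not reversed. The pieces of a subdivided equatorial edge are alternately reversed and not reversed, and the two end pieces are of the same kind as the whole edge. This proves (L3).

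Now consider a subdivided square. If it is cyclic, then so is its first piece, since $v<X_1<Y_1<v'$. Every remaining piece, and every piece of a flat square, must be shown to satisfy (L2). The labels of such a piece lift to a closed loop in an interval of length less than $\pi$. Its main diagonal joins some $X_i$ with $i$ odd to $Y_{i\pm1}$, so the required inequality is part of \eqref{eq:admissible}.

It remains to exclude saddles. A middle piece is not a saddle because $X_j<Y_j$ and $X_{j+1}<Y_{j+1}$. Suppose the first piece of a flat square is a saddle. Since $X_1<Y_1$, the upper pair is $\{v,Y_1\}$. Then $v>v'$ and $w'>v'$, and also $v'>w$, so the original square is a saddle. Suppose the last piece of a square is a saddle. Since $X_{N-1}<Y_{N-1}$, the upper pair is $\{w,Y_{N-1}\}$. Then $v<w$ and $w'<w<v'$, which contradicts (L1) or (L2) for the original square.
\end{proof}

\subsection{The open book of a labelling}

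Let $\C$ be the cone on $\partial\HH^2$, with points written $(\rho,\theta)$ for $0\le\rho\le1$. Fixing $o\in\HH^2$ identifies $\C$ with the closed unit disc and $\partial\HH^2$ with $\partial\C$. Let $D$ be the closed disc of radius $2$, and define $p\colon D\to\C$ by $p(\zeta)=\zeta/\max\{1,|\zeta|\}$.

\begin{definition}
A map $u$ from a subcomplex of a labelled grid to $\C$ is \emph{standard} if it sends each vertex to its label, and its restriction to each other cell is equivalent to the following model:
\begin{itemize}
\item for an edge $e$, the inclusion of $I(e)$ in $\partial\C$;
\item for a flat square $f$, the map $(x,y)\mapsto\gamma(x)$ on the diamond $|x|+|y|\le1$, where $\gamma\colon[-1,1]\to I(f)$ is a homeomorphism;
\item for a cyclic square, the map $p$;
\item for a cube, the map $(\zeta,z)\mapsto p(\zeta)$ on $D\times[0,1]$.
\end{itemize}
The \emph{binding} of $u$ is the set where $\rho=0$.
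\end{definition}

\begin{lemma}\label{lem:cells}
The following hold.
\begin{enumerate}
\item An equivalence between the boundaries of two standard cells of the same kind extends to an equivalence of the cells.
\item Let $u$ be standard on a cube $Q$, and let $e_0,e_1\colon D\to\partial Q$ be disjoint embeddings with $u\circ e_i=p$. Then there is an equivalence $D\times[0,1]\to Q$ restricting to $e_i$ on $D\times\{i\}$.
\item Let $g$ be a real function on a triangulated disc with no interior vertices, affine on triangles and nonconstant on every edge. If $g$ has one local maximum and one local minimum on the boundary, then it is equivalent to the diamond model.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For edges and cyclic squares there is nothing to prove. For diamonds, extend affinely over each vertical segment. For $D\times[0,1]$ we may assume, after a reflection, that the map is the identity on the two unit discs where $\rho<1$. Extend it by the identity over $\{|\zeta|\le1\}\times[0,1]$. It is now defined on the boundary of each meridian rectangle $[1,2]\times[0,1]$, and we extend by coning in each rectangle.

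(2) The part of $\partial Q$ where $\rho=1$ is equivalent to an annulus $\partial\C\times[0,1]$ with its projection. The circles $e_i(\partial D)$ are disjoint graphs of Lipschitz functions in this annulus. The region between them is therefore equivalent to $\partial D\times[0,1]$. Now apply (1).

(3) A level set contains no cycle, since $g$ has no interior extremum. At an intermediate value it has valence two at all interior points, and meets the boundary in exactly two points, neither of them isolated. So it is an arc. Let $s$ be arc length along these arcs, measured from one of the two monotone halves of the boundary. Then $(g,s)$ is a piecewise linear homeomorphism onto a region $0\le s\le h(g)$, where $h$ is piecewise linear and vanishes only at the two extreme values. Rescaling the vertical segments gives the diamond.
\end{proof}

\begin{proposition}\label{prop:openbook}
Let $u$ be a standard map on a labelled grid $G$, and let $G'$ be obtained by an admissible cut. Any standard map on a skeleton of $G'$ extends to a standard map on $G'$. For every standard map $u'$ on $G'$, there is a homeomorphism $\Phi$ preserving each cell of $G$ such that $u'=u\circ\Phi$.
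\end{proposition}

\begin{proof}
Extension over edges is clear. On a flat square, interpolate the lifted labels linearly over the two triangles on either side of the main diagonal. This is standard by Lemma \ref{lem:cells}(3). On a cyclic square use $p$. In both cases, precomposing with the cone on a homeomorphism of the boundary matches the given values on the edges.

Let $u'$ be standard on the $2$--skeleton of $G'$. We claim that it is standard on each square $f$ of $G$. By Lemma \ref{lem:cells}(1), we may assume that it is the piecewise linear interpolation on all flat pieces of $f$. If $f$ is flat, the claim follows from Lemma \ref{lem:cells}(3). If $f$ is cyclic and subdivided, the same statement shows that the union of its flat pieces is a diamond, with the edge $X_1Y_1$ as one monotone half of its boundary. Attaching this diamond to $D$ gives a region $|\zeta|\le2+h(\arg\zeta)$, with $h\ge0$ Lipschitz. Radial rescaling outside the unit disc identifies the region with $D$, which proves the claim. Lemma \ref{lem:cells}(1) now defines $\Phi$ on the $2$--skeleton of $G$.

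Let $Q$ be a cube of $G$. We have shown that $(\partial Q,u')$ is equivalent to $\partial(D\times[0,1])$. The boundaries of the $N-1$ new squares in $Q$ are disjoint Lipschitz graphs in the annulus $\rho=1$. Hence the boundary of each slab is also equivalent to $\partial(D\times[0,1])$, and $u'$ has a standard extension over it. For any such extensions, Lemma \ref{lem:cells}(2) gives charts on the slabs in which the new squares are end discs, parametrized in the same way from both sides. Stacking these charts shows that $u'$ is standard on $Q$. So $\Phi$ extends over $Q$.
\end{proof}

\begin{example}\label{ex:start}
On the unit cube, label the six vertices in \eqref{eq:hexagon} by the points at angles $0,\pi/6,\dots,5\pi/6$, as seen from $o$. Give both poles the third direction as axis. Label $000$ by $4\pi/6+\epsilon$ and $111$ by $\pi/6+\epsilon$, for a small $\epsilon>0$, and give every edge the shorter arc. This is a labelling without reversed edges. Going around the bottom and top squares in the order $00,10,11,01,00$, the lifted labels are approximately
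\[
\tfrac\pi6\,(4,6,7,8,10)\qquad\text{and}\qquad\tfrac\pi6\,(4,5,7,9,10).
\]
Interpolate bilinearly on the four sides. Then $(\theta,x_3)$ identifies their union with $\partial\C\times[0,1]$, and each side becomes a convex quadrilateral with $\theta$ nonconstant on its edges. Thus the labelling carries a standard map. The same is true after a sufficiently small change of the labels.
\end{example}

\section{Refinement with bounded geometry}\label{sec:refinement}

We now show that admissible cuts can be repeated forever without degeneration. Throughout, $N$ is a large odd integer.

\subsection{Balanced labellings}

From now on each vertex $x$ also carries a \emph{base point} $c_x\in\HH^2$, and so a frame $(c_x,\theta(x))$. Let $\psi_x\in\theta(x)$ be a unit vector for $c_x$, with sign determined by the lift in use. We abbreviate $[x,y]=[\psi_x,\psi_y]$ and $E(x,y)=E(c_x,c_y)$. By Lemma \ref{lem:basic}(1), $|[x,y]|\le E(x,y)$. The pair $x,y$ is \emph{$\kappa$--taut} if $|[x,y]|\ge\kappa E(x,y)$.

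Axial and reversed edges are the ones that can work against \eqref{eq:admissible}. The next definition requires them to be short.

\begin{definition}
A labelling with base points is \emph{balanced} if the following hold.
\begin{enumerate}
\item[(B1)] The base points of adjacent vertices are at distance at most $1$.
\item[(B2)] If $xy$ is a main diagonal or a non-axial polar edge, then $\sin\angle(\theta(x),\theta(y))\ge N^{-1/4}$.
\item[(B3)] The arc of a reversed edge has length between $\frac12N^{-5}$ and $2N^{-5}$. Every other equatorial edge $xy$ has $\sin\angle(\theta(x),\theta(y))\ge N^{-3}$.
\item[(B4)] The arc of an axial edge has length between $N^{-3}$ and $N^{-1/2}$. The lengths for two axial edges at the same pole differ by a factor of at most $2$.
\end{enumerate}
In (B2) and (B3), angles are measured at the base points of both ends. In (B4) they are measured at the base point of the pole.
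\end{definition}

It will be convenient to draw all frames from a discrete set. Fix a closed hyperbolic surface. By topological transitivity and the closing lemma, its geodesic flow has a closed orbit that is $N^{-10}$--dense in the unit tangent bundle. Take equally spaced points on this orbit, with spacing $\tau\le N^{-10}$, and let $\N$ be the set of all their lifts. Then $\N$ is an $N^{-9}$--dense set of frames. It is finite modulo a cocompact Fuchsian group, and invariant under the time $\tau$ map of the geodesic flow.

\begin{proposition}\label{prop:refine}
Let $N$ be a sufficiently large odd integer, and consider a balanced labelling with frames in $\N$. There are admissible cuts in the three coordinate directions, and base points for the resulting labelling, such that:
\begin{enumerate}
\item the new labelling is balanced and has its frames in $\N$;
\item the new base point of an old vertex $x$ lies on the ray from its old base point to $\theta(x)$;
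\item all new base points in an old cube are within distance $O(\log N)$ of the old base points of that cube.
\end{enumerate}
\end{proposition}

The proof occupies the next three subsections. It uses absolute constants $\kappa_0\ge\kappa_1\ge\kappa_2\ge\kappa_3>0$. We then choose $\delta>0$ much smaller than $\kappa_3$, and finally $N$. The notation $O(\cdot)$ and $o(\cdot)$ refers to $N\to\infty$ with $\delta$ fixed.

\subsection{Moving the base points}

For a pole $x$, let $\lambda_x$ be $\delta^{-1}$ times the greatest length of the arc of an axial edge at $x$. For every other vertex, let $\lambda_x=\delta^{-1}N^{-5}$. Move $c_x$ towards $\theta(x)$ by the distance $\log(1/\lambda_x)$, rounded to a multiple of $\tau$. The frames remain in $\N$.

\begin{lemma}\label{lem:move}
There is an absolute constant $\kappa_0>0$ such that, after this move, the following hold.
\begin{enumerate}
\item All main diagonals, and all edges that are neither axial nor reversed, are $\kappa_0$--taut.
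\item An axial or reversed edge $xy$ has $|[x,y]|\asymp\delta E(x,y)$. If it is reversed, then $E(x,y)\asymp1$ and its arc has length $\lesssim\delta$ at both base points. If it is axial, its arc has length $\lesssim\delta$ at the base point of the pole.
\item If the edge $vv'$ of a square is axial, then $E(v,w)E(v,v')\lesssim E(w,v')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:basic}(3), writing $s_{xy}$ for the sine of the angle before the move. For the pairs in (1), conditions (B2)--(B4) give $\lambda_x+\lambda_y=o(s_{xy})$. For the pairs in (2), they give $s_{xy}\asymp\delta\max\{\lambda_x,\lambda_y\}$, and for an axial edge the maximum is attained at the pole. This proves (1) and (2). In (3) the edge $vw$ is not axial, and $s_{vw}\asymp s_{wv'}$ because $N^{-1/2}=o(N^{-1/4})$. Hence
\[
E(v,w)E(v,v')\asymp\frac{s_{vw}}{\sqrt{\lambda_v\lambda_w}}\sqrt{\frac{\lambda_v}{\lambda_{v'}}}
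\asymp\frac{s_{wv'}}{\sqrt{\lambda_w\lambda_{v'}}}\asymp E(w,v').\qedhere
\]
\end{proof}

The frames of the old vertices will not change again during the proof of Proposition \ref{prop:refine}.

\subsection{The main estimate}

We cut in the directions $k=1,2,3$ in turn. Before cut $k$, we assume the following with $\kappa=\kappa_{k-1}$.
\begin{enumerate}
\item[(H1)] All main diagonals and non-axial polar edges are $\kappa$--taut. Any two vertices of a perpendicular square created by an earlier cut form a $\kappa$--taut pair.
\item[(H2)] The ends of an edge in a direction less than $k$ have base points at distance $O(N^{-1}\log N)$. If the edge is reversed, its arc has length $O(N^{-5})$.
\end{enumerate}
For $k=1$ this is Lemma \ref{lem:move}. A square parallel to direction $k$ is of one of three kinds. It is \emph{thin} if its other direction is less than $k$. Otherwise it is either \emph{old}, meaning a square of the original grid, or \emph{new}, meaning a perpendicular square created by the first cut.

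\smallskip
\emph{Base points.} Give each original cube coordinates $(x_1,x_2,x_3)\in[0,1]^3$, with its even pole at the origin. These agree on common faces. On an edge in direction $k$, join the base point of the end $x_k=0$ to that of the end $x_k=1$ by a geodesic. Place the base point of a new vertex with coordinates $x$ at the fraction
\[
\min\Big\{1,\ \max\Big\{0,\ 5x_k-1-\sum_{l\ne k}x_l\Big\}\Big\}
\]
of the way along it.

In the notation of Definition \ref{def:admissible}, write $\varphi(X_j)$ and $\varphi(Y_j)$ for these fractions measured from $c_v$ and $c_{v'}$, and put $\sigma=j/N$. Along each edge $\varphi$ is nondecreasing and changes by at most $5/N$ in each step. It equals $0$ for $\sigma\le1/5$ and $1$ for $\sigma\ge4/5$. If $|i-j|\le1$, then
\begin{align}
&|\varphi(X_i)-\varphi(Y_j)|\le6/N&&\text{in a thin square,}\label{eq:thin}\\
&\varphi(X_i)=1\ \text{ or }\ \varphi(Y_j)\le5/N&&\text{in an old square.}\label{eq:old}
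\end{align}
Indeed, in an old square the base point on the polar edge moves while $1/5\le\sigma\le2/5$, and the one on the equatorial edge moves while $2/5\le\sigma\le3/5$.

All the geodesics have length $O(\log N)$. So consecutive base points on an edge are at distance $O(N^{-1}\log N)$. By \eqref{eq:thin} and convexity of the distance function, the same holds for $X_i$ and $Y_j$ in a thin square. This preserves the first assertion of (H2).

\smallskip
\emph{Provisional labels.} Let $\nu$ be a small absolute multiple of $\kappa$, and let $\mu=\nu^2$. For a vertex with base point $c$ on a polar edge $vw$, put $A=1/E(c,c_v)$ and $B=1/E(c,c_w)$. Its provisional label is spanned by
\begin{equation}\label{eq:X}
\mathbf X=\alpha A\psi_v+\beta B\psi_w,\qquad
\alpha=\mu(1-\sigma),\qquad
\beta=\begin{cases}\sigma&\text{if $vw$ is axial,}\\1&\text{otherwise.}\end{cases}
\end{equation}
For a new vertex on an equatorial edge $v'w'$, define $A',B'$ in the same way and use
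\begin{equation}\label{eq:Y}
\mathbf Y=\alpha'A'\psi_{v'}+\beta'B'\psi_{w'},\qquad
\alpha'=\nu(2-\sigma)+1-\varphi,\qquad\beta'=\nu(1+\sigma)+\varphi .
\end{equation}
Formula \eqref{eq:Y} is symmetric in the two ends, so these vectors depend only on the edge and not on the square. The labels occur in strict order along each arc. Since $|A\psi_v|_c\le1$, and similarly for the other terms, all these vectors have norm at most $4$ at their base points. Note that $\mathbf X_N=\psi_w$. We put $\mathbf Y_0=\psi_{v'}$, which corresponds to $(\alpha',\beta')=(1,0)$.

Let $\widehat{\mathbf X}$ be defined by \eqref{eq:X} with $\beta$ replaced by $\max\{\beta,1/5\}$. It differs from $\mathbf X$ only on an axial edge, at a vertex with base point $c_v$. By Lemma \ref{lem:move}(2), the angle between the two vectors at this point is $\lesssim\delta$.

\begin{lemma}\label{lem:estimate}
For all $i,j$ as in \eqref{eq:admissible}, we have $[\widehat{\mathbf X}_i,\mathbf Y_j]\gtrsim\kappa^4E(X_i,Y_j)$.
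\end{lemma}

\begin{proof}
Write $X=X_i$ and $Y=Y_j$, and set
\[
t_1=AA'E(v,v'),\quad t_2=AB'E(v,w'),\quad t_3=BA'E(w,v'),\quad t_4=BB'E(w,w').
\]
Two applications of Lemma \ref{lem:basic}(2) give $E(X,Y)\lesssim t_1+t_2+t_3+t_4$. Let $d_l$ be obtained from $t_l$ by replacing $E(\cdot,\cdot)$ with $[\cdot,\cdot]$. Then $|d_l|\le t_l$, and
\[
\Delta:=[\widehat{\mathbf X}_i,\mathbf Y_j]=\alpha\alpha'd_1+\alpha\beta'd_2+\beta\alpha'd_3+\beta\beta'd_4 .
\]
Since $w<v'$ and the main diagonal is taut, $d_3\ge\kappa t_3$. The coefficients satisfy
\[
0\le\alpha\le\mu,\qquad\tfrac15\le\beta\le1,\qquad\nu\le\alpha'\le2,\qquad0\le\beta'\le2 .
\]
Moreover $\alpha\ge\mu/5$ unless $\varphi(X)=1$, and $\beta'\ge\nu$ unless $j=0$. The triangle inequality gives
\begin{align}
t_1\le t_3\ \text{ and }\ t_2\le t_4&\qquad\text{if }\varphi(X)=1,\label{eq:domX}\\
t_2\lesssim t_1\ \text{ and }\ t_4\lesssim t_3&\qquad\text{if }\varphi(Y)\le5/N.\label{eq:domY}
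\end{align}

\emph{Case 1: the square is thin.} Here $A\asymp A'$ and $B\asymp B'$. Also $E(v,v')\asymp E(w,w')\asymp1$ and $E(v,w')\asymp E(w,v')\asymp1/AB$. Thus $t_3\asymp1$, and every $t_l\lesssim1$. By (H2) we have $d_4\ge-o(1)$. The third term of $\Delta$ is $\gtrsim\kappa\nu$, while the first two have size $\lesssim\mu$. Since $\mu/\kappa\nu=\nu/\kappa$ is small, $\Delta\gtrsim\kappa\nu$.

\emph{Case 2: the square is new.} It is cyclic, so (L1) and (H1) give $d_l\ge\kappa t_l$ for all $l$. Discard the first two terms if $\varphi(X)=1$, and the second and fourth if $j=0$. The remaining coefficients are $\gtrsim\mu\nu$. By \eqref{eq:domX} and \eqref{eq:domY}, $\Delta\gtrsim\kappa\mu\nu\sum t_l$.

\emph{Case 3: the square is old and $\varphi(X)=1$.} Then $j\ge1$. If $ww'$ is not reversed, then $d_4\ge\kappa t_4$. If it is reversed, Lemma \ref{lem:move}(2) gives $|d_4|\lesssim\delta t_4$ and
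\[
t_4\asymp BB'\le B/B'=BA'E(w',v')\asymp t_3 .
\]
Either way, the last two terms of $\Delta$ have sum $\gtrsim\kappa\nu(t_3+t_4)$. By \eqref{eq:domX}, the first two have size $\lesssim\mu(t_3+t_4)$. Hence $\Delta\gtrsim\kappa\nu\sum t_l$.

\emph{Case 4: the square is old and $\varphi(X)<1$.} By \eqref{eq:old} we have $\varphi(Y)\le5/N$, so $\alpha'\ge1/2$ and $\beta'\le3\nu$. By \eqref{eq:domY},
\[
\beta(\alpha'd_3+\beta'd_4)\gtrsim\kappa t_3 .
\]
If $vv'$ is not axial, then $d_1\ge\kappa t_1$ by \eqref{eq:vv} and (H1). In the same way $\alpha(\alpha'd_1+\beta'd_2)\gtrsim\kappa\mu t_1$. If $vv'$ is axial, then $A/B\le E(v,w)$ and Lemma \ref{lem:move}(3) give $t_1\lesssim t_3$. The first two terms then have size $\lesssim\mu t_3$. Either way, $\Delta\gtrsim\kappa\mu\sum t_l$.

In every case $\Delta\gtrsim\kappa\mu\nu E(X,Y)\asymp\kappa^4E(X,Y)$.
\end{proof}

\subsection{Restoring balance}

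We finish by adjusting the provisional labels so that the axial and reversed pieces have the required lengths.

\begin{proof}[Proof of Proposition \ref{prop:refine}]
We first estimate the pieces of a subdivided edge. By Lemma \ref{lem:move} and (H1), every edge $xy$ in direction $k$ has $|[x,y]|\gtrsim\delta E(x,y)$. Let $s$ be the distance between two consecutive base points on a polar edge. Then
\[
|[\mathbf X_j,\mathbf X_{j+1}]|
=\frac{|[v,w]|}{E(v,w)}\big(\alpha_j\beta_{j+1}e^{s/2}-\alpha_{j+1}\beta_je^{-s/2}\big)\gtrsim\frac{\delta\mu}N .
\]
The same computation gives the same bound for consecutive vectors \eqref{eq:Y}. On the other hand, consecutive vectors differ by $O(N^{-1}\log N)$ in the norm of either base point. Their norms are bounded below independently of $N$. For $\widehat{\mathbf X}$ and $\mathbf Y$ this follows from Lemmas \ref{lem:estimate} and \ref{lem:basic}(1). When $\mathbf X\ne\widehat{\mathbf X}$, the two terms of \eqref{eq:X} make an acute angle at $c_v$, so the norm is at least $\alpha\ge\mu/2$.

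Consequently the arc of each piece has length between a fixed multiple of $1/N$ and $O(N^{-1}\log N)$, with two exceptions. These are the first piece of a non-axial polar edge, and the two end pieces of an equatorial edge. For them, \eqref{eq:X} and \eqref{eq:Y} show directly that the sine of the length is $\gtrsim\kappa$ and $\gtrsim\nu\delta$, respectively.

Now make the following adjustments to the new vertices.
\begin{enumerate}
\item[(a)] On each axial edge, move the label of $X_1$ towards $\theta(v)$ until the first arc has length $N^{-2}$.
\item[(b)] On each polar edge, move the label of every new pole $X_{2l}$ to the midpoint of the arc from $X_{2l-1}$ to $X_{2l+1}$, as seen from its own base point.
\item[(c)] On each reversed piece of an equatorial edge, move the label of one new endpoint towards the other end until the arc has length $N^{-5}$.
\item[(d)] Replace each new frame by a frame of $\N$ within distance $N^{-9}$.
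\end{enumerate}
These preserve the order of the labels along every edge. They change each label by an angle $\lesssim\delta$ at its base point. For (c) this uses Lemma \ref{lem:move}(2) if the whole edge is reversed. If it is not, its reversed pieces are not end pieces, and so they have length $o(1)$.

By Lemma \ref{lem:basic}(1), such changes alter $[X_i,Y_j]/E(X_i,Y_j)$ by $\lesssim\delta$, as does the passage from $\widehat{\mathbf X}$ to $\mathbf X$. Lemma \ref{lem:estimate} therefore gives
\[
[X_i,Y_j]\gtrsim\kappa^4E(X_i,Y_j)>0
\]
for all the pairs in \eqref{eq:admissible}. So the cut is admissible. The same inequality shows that the new edges, and the main diagonals of the pieces of subdivided squares, are taut.

For a new perpendicular square with vertices $X<Y<X'<Y'<X+\pi$, the Ptolemy identity and Lemma \ref{lem:basic}(2) give
\[
[X,X']\,[Y,Y']=[X,Y]\,[X',Y']+[Y,X']\,[X,Y']\gtrsim\kappa^8E(X,X')E(Y,Y').
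\]
Each factor on the left is at most the corresponding value of $E$, so both diagonals are taut. Thus (H1) and (H2) hold after the cut, with $\kappa_k$ a small absolute multiple of $\kappa_{k-1}^8$.

After the third cut, (H2) gives (B1). Then (H1) gives (B2) once $N^{-1/4}\le\kappa_3/2$. Every edge is now either a piece from the cut in its own direction, or a taut edge created by a later cut. Edges of the second kind are neither axial nor reversed, by Lemma \ref{lem:cut}. So (B3) follows from (c) and the estimates on pieces, and (B4) follows from (a), (b) and the same estimates. Items (2) and (3) hold by construction.
\end{proof}

\subsection{Finitely many local models}\label{subsec:finite}

Fix $N$ as in Proposition \ref{prop:refine}. Take the labelling of Example \ref{ex:start} with $\epsilon=N^{-2}$ and all base points equal to $o$, and round its frames to $\N$. This is a balanced labelling $G_0$. Iterating Proposition \ref{prop:refine} gives balanced labellings $G_n$. We regard $G_n$ as the subdivision of $[0,1]^3$ into cubes of side $N^{-n}$.

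The \emph{type} of a block of cells records its shape, parity classes, axes, frames and arcs, up to the action of $\PSL$. All frames lie in $\N$, and those of nearby vertices are a bounded distance apart. So for fixed $R$ and $m$, there are only finitely many types of blocks of at most $R$ adjacent cubes of any $G_n$, even when their next $m$ refinements and the intermediate cuts are included. We refer to this fact as \emph{finiteness}.

From now on every choice is made cell by cell, in order of dimension, once for each type. It is then carried to the other cells of that type by $\PSL$. This is unambiguous because $\PSL$ acts freely on frames. In this way Proposition \ref{prop:openbook} gives standard maps on all the $G_n$, and homeomorphisms relating consecutive ones, with finitely many local models.

\section{The fibration}\label{sec:fibration}

In this section we build $F$ from the sequence $G_n$ and prove that its fibers are uniformly hyperbolic. A constant is \emph{uniform} if it depends only on the data already fixed.

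We use the hyperboloid model $\HH^2\subset\R^{2,1}$, and write $\mathcal L$ for the closed forward light cone. For $c\in\HH^2$ and $\xi\in\partial\HH^2$, let $\ell_c(\xi)\in\mathcal L$ be the vector in direction $\xi$ with $\langle\ell_c(\xi),c\rangle=-1$. Vectors on a common ray are compared by their ratio. In upper half-plane coordinates,
\begin{equation}\label{eq:poisson}
\frac{\ell_{c'}(\xi)}{\ell_c(\xi)}=\frac{\operatorname{Im}c'}{|c'-\xi|^2}\cdot\frac{|c-\xi|^2}{\operatorname{Im}c}.
\end{equation}

\subsection{Growth along edges and flat squares}

We first show that, on edges and flat squares, the base points move towards the labels.

\begin{lemma}\label{lem:growth}
There are uniform constants $a>0$ and $q>1$ with the following property. Let $f_0$ be an edge or flat square of $G_n$, and let $f_k\subset f_0$ be a cell of $G_{n+k}$ of the same dimension. If $c$ and $c'$ are base points of vertices of $f_0$ and $f_k$, then $\ell_{c'}(\xi)\ge aq^k\ell_c(\xi)$ for all $\xi\in I(f_k)$.
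\end{lemma}

\begin{proof}
Let $f_0\supset f_1\supset\dots\supset f_k$ be the intermediate cells. Their arcs are nested, and a vertex of $f_j$ that is not a vertex of $f_{j-1}$ has its label in the interior of $I(f_{j-1})$. Choose upper half-plane coordinates in which $c=i$, and in which $\infty$ is the midpoint of the complement of $I(f_0)$ as seen from $c$.

We claim that $\angle_{c_x}(\theta(x),\infty)$ is uniformly bounded below, for every vertex $x$ of every $f_j$. For $j=0$ this follows from finiteness. If $x$ is not a vertex of $f_{j-1}$, finiteness bounds from below the angle between $\theta(x)$ and the complement of $I(f_{j-1})$. If $x$ is a vertex of $f_{j-1}$, then its base point has moved towards $\theta(x)$, and the angle has not decreased. This proves the claim.

So $|\theta(x)-c_x|$ is at most a uniform multiple of $\operatorname{Im}c_x$. By (B1), all base points of $f_j$ have heights comparable to a single number $y_j$. The interval $I(f_j)\subset\R$ is spanned by the labels of its vertices, so it lies within a uniform multiple of $y_j$ of these base points. By finiteness it has definite angular length as seen from them. Hence its Euclidean length is comparable to $y_j$.

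At most one vertex of $f_{j+1}$ is a vertex of $f_j$, so $I(f_{j+1})\ne I(f_j)$. By finiteness the difference has definite angular length as seen from the base points of $f_j$. Therefore the Euclidean lengths of the $I(f_j)$ decrease by a uniform factor at each step, and $y_k$ decays exponentially. By \eqref{eq:poisson}, the ratio $\ell_{c'}(\xi)/\ell_c(\xi)$ is at least a uniform multiple of $1/y_k$.
\end{proof}

\subsection{A submersion to the light cone}

Let $\Sigma$ be the double of $[0,1]^3$ along its boundary, with its piecewise Euclidean metric $g_\Sigma$. We double all grids and maps. For a large integer $m$ put $\G_n=G_{mn}$, and let $u_n=(\rho_n,\theta_n)\colon\Sigma\to\C$ be its standard map. There are homeomorphisms $\Phi_n$, preserving each cell of $\G_n$, with $u_{n+1}=u_n\circ\Phi_n$.

For $n\ge1$, define $c_n\colon\Sigma\to\HH^2$ by interpolating the base points multilinearly in $\R^{2,1}$ and normalizing. Put $c_0=o$. Define
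\[
U_n\colon\Sigma\to\mathcal L,\qquad U_n(x)=\rho_n(x)\,\ell_{c_n(x)}(\theta_n(x)).
\]

\begin{lemma}\label{lem:monotone}
If $m$ is large enough, there are $\eta>0$ and homeomorphisms $\Theta_n$ of $\Sigma$, preserving each cell of $\G_n$ and having finitely many local models, such that
\[
\theta_{n+1}=\theta_n\circ\Theta_n,\qquad U_{n+1}\ge2\,U_n\circ\Theta_n,
\]
and $\rho_n\circ\Theta_n=\eta\rho_{n+1}$ near the binding.
\end{lemma}

\begin{proof}
Let $S$ be the union of the edges and flat squares of $\G_n$, and put $c'=c_{n+1}\circ\Phi_n^{-1}$. By Lemma \ref{lem:growth} and (B1), we can choose $m$ so that
\begin{equation}\label{eq:gain}
\ell_{c'(x)}(\theta_n(x))>2\,\ell_{c_n(y)}(\theta_n(x))
\end{equation}
whenever $x\in S$ and $y$ lies in a cube containing $x$. By continuity, this persists for $x$ in a neighborhood $O$ of $S$.

In the chart $D$ of each cyclic square, take a concentric disc of radius slightly less than $2$, so that the closed annulus outside it lies in $O$. Reparametrize the smaller disc by $D$, preserving $u_n$. By Lemma \ref{lem:cells}(2), each cube has a chart $D\times[0,1]$ with two of these discs as its ends. The side of the cylinder lies in $O$.

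For small $\eta$, let $h\colon[0,2]\to[0,2]$ be the homeomorphism which equals $\eta r$ for $r\le2-\eta$ and is affine on $[2-\eta,2]$. In each chart, put
\[
\Psi(\zeta,z)=\big(h(|\zeta|)\,\zeta/|\zeta|,\ z\big).
\]
These maps agree on the end discs and fix the sides. So they define a homeomorphism $\Psi$ of $\Sigma$ preserving $\theta_n$ and every cell. We claim that
\[
\rho_n(x)\,\ell_{c'(x)}(\theta_n(x))\ge2\,\rho_n(\Psi x)\,\ell_{c_n(\Psi x)}(\theta_n(x)).
\]
For small $\eta$, the region $|\zeta|\ge2-\eta$ lies in $O$. There the claim follows from \eqref{eq:gain}, since $\rho_n\circ\Psi\le\rho_n$. Elsewhere $\rho_n\circ\Psi\le2\eta\rho_n$, and the claim follows because $c'(x)$ and $c_n(\Psi x)$ are a uniformly bounded distance apart. By finiteness, one value of $\eta$ serves for all cubes and all $n$. Take $\Theta_n=\Psi\circ\Phi_n$.
\end{proof}

By the Alexander trick there is an isotopy $\Theta_{n,t}$ from the identity to $\Theta_n$, preserving each cell, whose trace on $\Sigma\times[0,1]$ is bi-Lipschitz. Explicitly, extend the trace over $f\times[0,1]$ by coning from the center, for the cells $f$ in order of dimension.

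Since $(\Sigma,u_0)$ is the double of the model cylinder, it is equivalent to $\partial(\C\times\C)$ with the first projection. Use this identification to form
\[
W=(\C\times\C)\cup\big(\Sigma\times[0,\infty)\big).
\]
Give the first part a Euclidean metric, and the second the metric $dt^2+N^{2mt}g_\Sigma$. Comparison with polar coordinates shows that $W$ is bi-Lipschitz to $\HH^4$, and we identify the two. The \emph{chambers} $Q\times[n,n+1]$, for cubes $Q$ of $\G_n$, are all isometric.

Define $U\colon W\to\mathcal L$ on $\C\times\C$ by applying $(\rho,\theta)\mapsto\rho\,\ell_o(\theta)$ to the first factor. For $0\le t\le1$, put
\begin{equation}\label{eq:U}
U(x,n+t)=\big((1-t)\,U_n+t\,U_{n+1}\circ\Theta_n^{-1}\big)\big(\Theta_{n,t}(x)\big).
\end{equation}
The two summands lie on the same ray, so $U$ takes values in $\mathcal L$.

\begin{lemma}\label{lem:U}
The map $U$ is a Lipschitz submersion.
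\end{lemma}

\begin{proof}
Put $H_n=\Theta_0\circ\dots\circ\Theta_{n-1}$ and $V_n=U_n\circ H_n^{-1}$. Every $V_n$ has direction $\theta_0$, and $V_{n+1}\ge2V_n$. The map $(x,n+t)\mapsto(H_n\Theta_{n,t}(x),n+t)$ is a locally bi-Lipschitz change of coordinates. It turns $U$ into
\[
V(x,n+t)=(1-t)V_n(x)+tV_{n+1}(x).
\]
In the interior of $\C\times\C$, the map $U$ is a projection. In a radial collar of its boundary, $U$ has the form $V(x,t)=(1+t)V_0(x)$ with $t\le0$.

Away from the binding, $\Sigma$ has local coordinates $(\theta_0,y_1,y_2)$. The size $-\langle V,o\rangle$ is locally Lipschitz, and increases with $t$ at a rate that is locally bounded below. So $(y_1,y_2,V)$ is a bi-Lipschitz chart.

Near a point of the binding, use coordinates $(\zeta,z)\in\C\times\partial\C$ on $\Sigma$. By the last assertion of Lemma \ref{lem:monotone}, $V$ is a sum of at most three terms of the form $a\,|\zeta|\,\ell_c(\zeta/|\zeta|)$. Here $a\ge0$ and $c\in\HH^2$ are Lipschitz functions of $(\zeta,z,t)$, and the coefficients $a$ do not all vanish. Freezing each $a$ and $c$ at the given point produces a homogeneous bi-Lipschitz map from the $\zeta$--plane onto $\mathcal L$. Its difference from $V$ has arbitrarily small Lipschitz constant near the point, because $\ell_c(\xi)$ is smooth in $(c,\xi)$. So $(z,t,V)$ is a bi-Lipschitz chart.
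\end{proof}

\subsection{A submersion to the hyperbolic plane}

Define $c\colon W\to\HH^2$ by normalizing $(1-t)c_n+tc_{n+1}$ on $\Sigma\times\{n+t\}$, and by $c=o$ on $\C\times\C$. For $M>0$, set
\begin{equation}\label{eq:F}
F=MU+\omega c,\qquad\text{where}\quad\omega=\sqrt{1+r^2}-r,\quad r=-\langle MU,c\rangle\ge0 .
\end{equation}
Then $0<\omega\le1$ and $\langle F,F\rangle=-2\omega r-\omega^2=-1$. So $F$ maps $W$ to $\HH^2$.

\begin{proposition}\label{prop:F}
For large $M$, the map $F\colon\HH^4\to\HH^2$ is a uniform Lipschitz submersion.
\end{proposition}

\begin{proof}
By finiteness, the pair $(U,c)$ has finitely many models, up to $\PSL$, on the union of a chamber with the chambers that touch it. In particular $c$ is $K$--Lipschitz for some $K$.

Given $x_0\in W$, let $P$ be the orthogonal projection of $\R^{2,1}$ onto the Euclidean plane $c(x_0)^\perp$. It is bi-Lipschitz on $\mathcal L$ and a diffeomorphism on $\HH^2$. By Lemma \ref{lem:U} and compactness of the chambers, there is a chart $(z,PU)$ near $x_0$ whose bi-Lipschitz constant $L$ does not depend on $x_0$. Now
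\[
M^{-1}PF=PU+M^{-1}\omega\,Pc .
\]
Since $Pc(x_0)=0$ and $\omega\le1$, the map $\omega\,Pc$ is $2K$--Lipschitz on a small enough neighborhood of $x_0$. Hence $(z,F)$ is a chart near $x_0$ whenever $M>4KL$. Fix such an $M$. The map $F$ has finitely many local models as well, so compactness makes its charts uniform.
\end{proof}

\subsection{Hyperbolicity of the fibers}

By Lemma \ref{lem:bundle}, the fibers $\F_b=F^{-1}(b)$ are planes, and distance in a fiber is bounded by a fixed function of distance in $\HH^4$. The fibers also have uniformly bi-Lipschitz charts on balls of a fixed radius.

For each $n\ge1$ and each cube of $\G_{n-1}$, choose one cyclic square $f$ of $\G_n$ in the interior of that cube. It determines a properly embedded plane
\[
P_f=\big(f\times\{n\}\big)\cup\big(\partial f\times[n,\infty)\big).
\]
We call $f\times\{n\}$ the \emph{top} of $P_f$.

\begin{lemma}\label{lem:planes}
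The planes $P_f$ have the following properties.
\begin{enumerate}
\item Every point of $\HH^4$ is uniformly close to the top of some $P_f$.
\item Every unit ball meets a uniformly bounded number of the $P_f$.
\item For $x\in P_f$, the distance from $x$ to the top is bounded by a fixed function of the distance from $F(x)$ to the image of the top.
\item The proper map $F|_{P_f}\colon P_f\to\HH^2$ has degree $\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) holds because every chamber contains a top. For (2), a chosen square of $\G_n$ misses the $2$--skeleton of $\G_{n-1}$, so the chosen squares are pairwise disjoint. If $P_f$ meets the chamber $Q\times[j,j+1]$, then $f$ is a subcomplex of $\G_{j+1}$ meeting $Q$. So $f$ contains one of the boundedly many vertices of $\G_{j+1}$ in $Q$.

Let $f$ be a chosen square of $\G_n$. The homeomorphisms $\Theta_j$ and $\Theta_{j,t}$ with $j\ge n$ preserve $\partial f$. By \eqref{eq:U} and Lemma \ref{lem:monotone}, for each $t\ge n$ there is a homeomorphism $x\mapsto x'$ of $\partial f$ such that
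\[
U(x,t)\ge2^{t-n-1}\,\ell_{c_n(x')}(\theta_n(x')).
\]
Let $b$ lie in the image of the top. It is uniformly close to $c_n(x')$. By \eqref{eq:F},
\[
\cosh d(F(x,t),b)\ge-M\langle U(x,t),b\rangle,
\]
and the right side is at least a uniform multiple of $2^{t-n}$. This proves (3).

For (4), consider the homotopy $MU+s\omega c$, $0\le s\le1$, on $\partial f\times\{t\}$, viewed in the closed Klein disc. These vectors have square norm in $[-1,0]$. For large $t$ their inner product with $b$ is less than $-1$, so none of them is a multiple of $b$. At $s=0$ the loop is a homeomorphism onto $\partial\HH^2$, because $f$ is cyclic. Hence $F(\partial f\times\{t\})$ winds once around $b$.
\end{proof}

\begin{proposition}\label{prop:isoperimetric}
There is a uniform constant $K$ such that every Jordan domain $\Omega$ with rectifiable boundary in a fiber satisfies $\operatorname{Area}(\Omega)\le K\operatorname{Length}(\partial\Omega)$.
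\end{proposition}

\begin{proof}
Let $\Omega\subset\F_b$, and let $l$ be the length of $\partial\Omega$. If $l$ is small, then $\partial\Omega$ bounds a small disc in a chart. This disc is $\Omega$, and the inequality is clear. So it suffices to bound the area by a uniform multiple of $l+1$. For fixed $R$, the points within fiber distance $R$ of $\partial\Omega$ satisfy such a bound.

By the linear isoperimetric inequality in $\HH^4$ \cite[Chapter III.H.2]{BH}, the loop $\partial\Omega$ bounds a singular disc $\Omega'$ whose image is covered by at most a uniform multiple of $l+1$ unit balls. By Lemma \ref{lem:planes}(2), the number of planes $P_f$ meeting $\Omega'$ satisfies a bound of the same form.

Let $y\in\Omega$ be at fiber distance more than $R$ from $\partial\Omega$, and choose $P_f$ with its top uniformly close to $y$. By Lemma \ref{lem:planes}(3), the set $P_f\cap\F_b$ is uniformly close to $y$ in $\HH^4$, and therefore also in $\F_b$. For a suitable uniform $R$, this set lies in the interior of $\Omega$. Since $F$ is locally a projection, the mod $2$ intersection number of $\Omega$ with $P_f$ equals the mod $2$ degree of $F|_{P_f}$, which is $1$. The cycle $\Omega-\Omega'$ is null-homologous in $\HH^4$. Hence $P_f$ meets $\Omega'$.

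Thus every such $y$ is uniformly close to the top of a plane meeting $\Omega'$. The part of $\F_b$ near any one top has uniformly bounded area, and the proposition follows.
\end{proof}

We can now prove the main theorem. The remaining step is the length--area argument of Ahlfors \cite{Ahlfors}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:F} and Lemma \ref{lem:bundle}, $F$ is a uniform Lipschitz submersion and a metric bundle whose fibers are planes. Every $P_f$ meets every fiber, by Lemma \ref{lem:planes}(4). Every neighborhood of a point of $\partial\HH^4$ contains some $P_f$. So every fiber accumulates on all of $\partial\HH^4$.

It remains to compare $\F_b$ with $\HH^2$. We use two standard facts about plane quasiconformal maps: the measurable Riemann mapping theorem, and the fact that a quasiconformal embedding of a disc is quantitatively quasisymmetric on a smaller concentric disc \cite{AIM}. By the first, the induced measurable Riemannian metric makes $\F_b$ a Riemann surface, and its bi-Lipschitz charts are uniformly quasiconformal.

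Fix $y\in\F_b$, and let $\phi$ be a conformal map from $\F_b$ onto the plane or the unit disc, with $\phi(y)=0$. Let $a(r)$ and $l(r)$ be the area and the boundary length of $\{|\phi|\le r\}$. The Cauchy--Schwarz inequality gives $l(r)^2\le2\pi r\,a'(r)$ for almost every $r$. By Proposition \ref{prop:isoperimetric}, $a(r)^2\le2\pi K^2r\,a'(r)$. Integrating gives
\[
\log(r_2/r_1)\le2\pi K^2/a(r_1)\qquad\text{for }r_1<r_2 .
\]
So the target of $\phi$ is the unit disc, and $a(r)\le2\pi K^2/\log(1/r)$.

Let $B_y$ be the ball in $\F_b$ about $y$ of a small fixed radius. Its area is uniformly bounded below, so $\phi(B_y)$ contains a point at a uniform distance from $0$. By quasisymmetry, $\phi(B_y)$ contains a disc of uniform radius about $0$. On the other hand, $B_y$ is surrounded in its chart by an annulus whose modulus is uniformly bounded below. Hence $\phi(B_y)$ has uniformly bounded diameter in the Poincar\'e metric.

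Changing $y$ changes $\phi$ only by an isometry of the Poincar\'e disc. Thus a single map $\phi\colon\F_b\to\HH^2$ carries every $B_y$ to a set of uniformly bounded diameter which contains a ball of uniform radius about $\phi(y)$. Both spaces are geodesic, so $\phi$ and $\phi^{-1}$ are coarsely Lipschitz with uniform constants. Therefore $\F_b$ is quasi-isometric to $\HH^2$, uniformly in $b$.
\end{proof}

\end{document}
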